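\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{Theo}{Theorem}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Theo]{Remark}
\newtheorem*{Intuit}{Strategy of the proof (informal)}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sv}{\mathsf v}
\newcommand{\sr}{\mathsf r}
\newcommand{\ve}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Ran}{\operatorname{Ran}}

\title{Stability of the constant states in the augmented Born-Infeld system for non-localized data}
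\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We study the augmented Born-Infeld system in three space dimensions, under its differential constraints. We prove that every perturbation of an admissible constant state which is small in $H^{15}$ generates a global solution, and that this solution scatters. No weighted norm and no angular regularity is assumed. The result covers the Born-Infeld equations around any constant field and the irrotational Chaplygin gas.
\end{abstract}

\tableofcontents

\section{Introduction}

The Born-Infeld equations of nonlinear electrodynamics on $\R^3$ are
\begin{equation}\label{BI}
\partial_tB+\nabla\wedge\frac{B\wedge P+D}{h}=0,\qquad \partial_tD+\nabla\wedge\frac{D\wedge P-B}{h}=0,\qquad \nabla\cdot B=\nabla\cdot D=0,
\end{equation}
with $P=D\wedge B$ and $h=(1+|B|^2+|D|^2+|P|^2)^{1/2}$. Brenier \cite{Bre} made $h$ and $P$ independent unknowns and obtained a symmetric hyperbolic system for $U=(\tau,v,b,d)=h^{-1}(1,P,B,D)$, the augmented Born-Infeld system:
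\begin{equation}\label{ABI}
\left\{\begin{array}{l}
\partial_t\tau+v\cdot\nabla\tau-\tau\nabla\cdot v=0,\\
\partial_tv+v\cdot\nabla v-b\cdot\nabla b-d\cdot\nabla d-\tau\nabla\tau=0,\\
\partial_tb+v\cdot\nabla b-b\cdot\nabla v+\tau\nabla\wedge d=0,\\
\partial_td+v\cdot\nabla d-d\cdot\nabla v-\tau\nabla\wedge b=0.
\end{array}\right.
\end{equation}
Anjolras \cite{Anj} showed that its flow preserves the constraints
\begin{equation}\label{cont}
\tau\nabla\cdot b=b\cdot\nabla\tau,\qquad \tau\nabla\cdot d=d\cdot\nabla\tau,\qquad \tau\nabla\wedge v=b\cdot\nabla d-d\cdot\nabla b.
\end{equation}
Call a constant state $U_0$ admissible if $\tau_0>0$. The main theorem of \cite{Anj} gives global existence, $t^{-1}$ decay and scattering for constrained data $U_0+\phi$, provided that $\|\phi\|_{H^N}$ (with $N$ large) and $\|\jp x^2\phi\|_{H^6}$ are small. We remove the weighted assumption.

\begin{Theo}\label{th1}
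Let $U_0$ be an admissible constant state. If $U_0+\phi$ satisfies \eqref{cont} and $\|\phi\|_{H^{15}}$ is small enough, then the solution of \eqref{ABI} with data $U_0+\phi$ is global. The perturbation stays small in $H^{14}$, tends to $0$ in $W^{1,\infty}$, and scatters to a solution of the linearized system.
\end{Theo}

Solutions of \eqref{BI} satisfy \eqref{cont}, and so do irrotational flows of the Chaplygin gas ($b=d=0$). The theorem therefore applies to both.

\paragraph{Comparison with earlier work}
The classical theory of the null condition \cite{Chr,Kla} needs data that decay at infinity, and so do the stability theorems for the zero solution of \eqref{BI} in \cite{CH,Spe}. The space-time resonance method of \cite{PS,Anj} uses the weight $|x|^2$.

Three recent papers weaken such assumptions. Gao and Yin \cite{GY} treat the irrotational Chaplygin gas for data that are small in $H^{15}$ and in a norm with weight $\jp x^{1+\mu}$, $\mu>0$. They are motivated by a conjecture of Majda \cite[p.~89]{Maj}, which concerns unweighted $H^s$ data. Theorem \ref{th1} proves its small irrotational case for $s\ge15$. Zhang and Zhou \cite{ZZ} treat scalar equations with the null condition at low regularity, assuming slightly more than two angular derivatives. Gao, Li and Yin \cite{GLY} consider \emph{cubic} quasilinear wave systems. They obtain global solutions with a weight $\jp x^\mu$, and a lifespan $e^{c/\ve^2}$ for unweighted data of size $\ve$. The obstacle there is the failure of the $L^2_tL^\infty_x$ Strichartz estimate \cite{MS}. For \eqref{ABI} we must also handle quadratic terms. Global solutions with non-localized data are known for cubic quasilinear Schr\"odinger flows and for gravity waves \cite{IT,IPT}.

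We use several known tools: normal forms \cite{Sha} and modified energies \cite{HITW}, the spaces $\sU^r,\sV^r$ of Koch and Tataru as presented in \cite{HHK}, and the improved Strichartz estimate of \cite{KT}. Optimizing an $L^q$ bound at the price of a small loss of regularity is an idea from two-dimensional fluids \cite{Yud,BC}. Our Hamiltonian variables extend the usual ones for the Chaplygin gas \cite{Jac}.

\section{Outline of the article}

In section \ref{sec_struct}, we choose variables in which the constraints are linear, so that no non-dispersive component remains. We then show that the quadratic interactions vanish to \emph{second} order on parallel waves. Section \ref{sec_main} states the precise theorem and two a priori estimates, and section \ref{sec_gen} collects general inequalities.

Section \ref{sec_disp} proves Strichartz estimates with a loss of derivatives. For $\frac1p+\frac1q=\frac12$, a solution of size $\ve$ has $L^p_tL^q_x$ norm $O(\ve\sqrt q)$.

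Section \ref{sec_en} contains the energy estimate. At frequency $\Lambda$, the $L^p_tL^q_x$ norm with $q\sim\log\Lambda$ can replace the missing $L^2_tL^\infty_x$ norm. If the energy grows at a rate quadratic in this norm, then it is multiplied by at most $e^{C\ve^2q}\sim\Lambda^{C\ve^2}$. This is a small loss of regularity, uniform in time. The main work is to obtain a quadratic rate, since the normal form is singular on parallel waves. We apply it only on time intervals selected according to the solution and to the angle of the interaction.

Section \ref{sec_scat} improves the loss to $\Lambda^{o(1)}$ and proves scattering.

\section{Structure of the equations}\label{sec_struct}

By Galilean invariance, which preserves \eqref{cont}, we assume $v_0=0$.

\subsection{Hamiltonian form}

Set $h=1/\tau$, $(P,B,D)=h(v,b,d)$ and $m=v-h\,d\wedge b$, so that $P=hm+D\wedge B$. Let
\[ \cH(h,m,B,D)=\frac{1+|B|^2+|D|^2+|P|^2}{2h},\qquad |\xi|_U^2=\tau^2|\xi|^2+(b\cdot\xi)^2+(d\cdot\xi)^2. \]

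\begin{Lem}\label{lem_ham}
The constraints \eqref{cont} are equivalent to $\nabla\cdot B=\nabla\cdot D=0$, $\nabla\wedge m=0$. At any point where they hold, \eqref{ABI} is equivalent to
\begin{equation}\label{ham}
\partial_th=-\nabla\cdot\cH_m,\quad \partial_tm=-\nabla\cH_h,\quad \partial_tB=-\nabla\wedge\cH_D,\quad \partial_tD=\nabla\wedge\cH_B.
\end{equation}
\end{Lem}

\begin{proof}
The first two constraints mean $\nabla\cdot B=\nabla\cdot D=0$. They imply $\nabla\wedge(h\,d\wedge b)=h(b\cdot\nabla d-d\cdot\nabla b)$, which identifies the third.

We have $\cH_m=P$, $\cH_D=d+B\wedge v$ and $\cH_B=b+v\wedge D$. Under the divergence constraints, \eqref{ABI} is equivalent to its conservative form \cite{Bre}. This consists of the equations for $h,B,D$ in \eqref{ham} and of
\begin{equation}\label{mom}
\partial_tP+\nabla\cdot\big(h(v\otimes v-b\otimes b-d\otimes d)\big)=\nabla\tau,
\end{equation}
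where $\nabla\cdot(X\otimes Y)=\partial_j(X_jY)$. Differentiating $P=hm+D\wedge B$ and using the constraints gives
\[ \partial_tP=h(\partial_tm+\nabla\cH_h)-\nabla(h\cH_h+B\cdot\cH_B+D\cdot\cH_D-\cH)-\nabla\cdot(P\otimes m-B\otimes\cH_B-D\otimes\cH_D). \]
Let $\Delta=v\cdot(D\wedge B)$. The second bracket equals $\Delta-\tau$. The third equals $h(v\otimes v-b\otimes b-d\otimes d)-\Delta I$, because $v\otimes(D\wedge B)+B\otimes(v\wedge D)+D\otimes(B\wedge v)=\Delta I$. So \eqref{mom} is equivalent to the equation for $m$.
\end{proof}

\begin{Prop}
After a linear change of $x$ and an analytic change of unknown $U\mapsto u\in\R^{10}$ sending $U_0$ to $0$, the system \eqref{ABI}, \eqref{cont} becomes
\begin{equation}\label{equ}
\partial_tu=\cJ(\nabla)H'(u),\qquad \widehat u(\xi)\in\Ran\cJ(\xi).
\end{equation}
Here $\cJ(\xi)$ is real, symmetric and linear in $\xi$, the function $H$ is analytic, and its gradient is $H'(u)=u+Q(u,u)+O(|u|^3)$. For small $u$ and $\omega\in S^2$, the matrix $A(u,\omega)=\cJ(\omega)H''(u)$ is diagonalizable with eigenvalues $0$, $\ell(u,\omega)$, $-\ell(u,-\omega)$, where $\ell$ is smooth and $\ell(0,\omega)=1$.
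\end{Prop}

\begin{proof}
With $Y=(h,m,B,D)$, \eqref{ham} reads $\partial_tY=\cJ_0(\nabla)\cH'(Y)$. The matrix $\cJ_0(\xi)$ is symmetric, and its range $\{m\parallel\xi;\ B,D\perp\xi\}$ describes the constraints. Since $P_0=0$, the Hessian $M$ of $\cH$ at $Y_0$ is the positive definite form
\[ \tau_0^3\dot h^2+\tau_0\big(|\dot B-b_0\dot h|^2+|\dot D-d_0\dot h|^2+|\dot P|^2\big). \]
Take $u=M^{1/2}(Y-Y_0)$ and $\cJ=M^{1/2}\cJ_0M^{1/2}$, and let $H$ be $\cH$ minus its affine part.

Lemma \ref{lem_ham} is a pointwise statement. Hence the restriction of $A(u,\xi)$ to its range $\Ran\cJ(\xi)$ is conjugate to the symbol of \eqref{ABI} restricted to
\[ \tau\xi\cdot\dot b=(b\cdot\xi)\dot\tau,\qquad \tau\xi\cdot\dot d=(d\cdot\xi)\dot\tau,\qquad \tau\xi\wedge\dot v=(b\cdot\xi)\dot d-(d\cdot\xi)\dot b. \]
That symbol is $-v\cdot\xi+A'$, with
\[ A'\dot U=\big(\tau\xi\cdot\dot v,\ \tau\xi\dot\tau+(b\cdot\xi)\dot b+(d\cdot\xi)\dot d,\ (b\cdot\xi)\dot v-\tau\xi\wedge\dot d,\ (d\cdot\xi)\dot v+\tau\xi\wedge\dot b\big). \]
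Substituting the three relations gives $A'^2\dot U=|\xi|_U^2\dot U$. Thus $\ell=-v\cdot\xi+|\xi|_U$. Finally, choose coordinates in which $|\xi|_{U_0}=|\xi|$.
\end{proof}

\subsection{The null structure}

Let $\Pi(u,\omega)$ be the spectral projection of $A(u,\omega)$ for $\ell(u,\omega)$. The projection $\Pi(\omega)=\Pi(0,\omega)$ is orthogonal. Define the linear form $\ell'$ and the bilinear map $G$ by
\[ \ell'(\omega_1,\omega_2)=\partial_u\ell(0,\omega_2)\Pi(\omega_1),\qquad G(\omega_1,\omega_2,\omega_3)=\Pi(\omega_3)Q\big(\Pi(\omega_1)\cdot,\Pi(\omega_2)\cdot\big). \]
Differentiate $\Pi A=\ell\Pi$ at $u=0$ and compose on the right with $\Pi(\pm\omega)$. This gives
\begin{equation}\label{pert}
2G(\omega_1,\omega,\omega)=\ell'(\omega_1,\omega)\Pi(\omega),\qquad G(\omega_1,-\omega,\omega)=\partial_u\Pi(0,\omega)[\Pi(\omega_1)\cdot]\,\Pi(-\omega).
\end{equation}

\begin{Prop}\label{prop_null}
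The functions $\ell'$ and $G$ vanish, together with their first derivatives, when all their arguments coincide.
\end{Prop}

\begin{proof}
The conservation laws for $h$ and $P$ say that $\partial_i\mathcal T^{ij}(u)=0$ in space-time. Here $\mathcal T$ is the symmetric tensor with $\mathcal T(k,k)=h\big((k_0+v\cdot\xi)^2-|\xi|_U^2\big)$ for $k=(k_0,\xi)$.

Let $X\in\Ran\Pi(\omega_1)$, $\dot{\mathcal T}=\partial_u\mathcal T(0)X$ and $k_j=(1,\omega_j)$. Since $Xe^{i(t+\omega_1\cdot x)}$ solves the linearized system, $\dot{\mathcal T}(k_1,\cdot)=0$. Also $\mathcal T(u)(k,k)=0$ for $k=(\ell(u,\omega_2),\omega_2)$. Differentiating this identity,
\[ -2h_0\,\ell'(\omega_1,\omega_2)X=\dot{\mathcal T}(k_2,k_2)=\dot{\mathcal T}(k_2-k_1,k_2-k_1)=O(|\omega_1-\omega_2|^2). \]
By \eqref{pert}, $G$ and $\nabla_{\omega_1}G$ then vanish on the diagonal. So do the other derivatives, since the trilinear form $\langle Q(\cdot,\cdot),\cdot\rangle=\frac12H'''(0)$ is symmetric.
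\end{proof}

\section{Main result}\label{sec_main}

\begin{Theo}\label{th2}
Let $U_0$ be admissible. There is $\delta>0$ such that, if $\|\phi\|_{H^{15}}\le\delta$ and $U_0+\phi$ satisfies \eqref{cont}, then \eqref{ABI} has a unique solution $U\in U_0+C([0,\infty),H^{15})$ with these data. For every $p>2$,
\[ \|U-U_0\|_{L^\infty_tH^{14}}+\|U-U_0\|_{L^p_tW^{6,\infty}}\le C_p\|\phi\|_{H^{15}}. \]
There is a solution $U_{\rm lin}$ of the linearization of \eqref{ABI}, \eqref{cont} at $U_0$ with the following property. If $\phi\in H^s$ with $s\ge15$ (no smallness in $H^s$ is needed), then for every $s'<s$ the perturbation is bounded in $H^{s'}$ and
\[ \lim_{t\to\infty}\|U(t)-U_0-U_{\rm lin}(t)\|_{H^{s'}}=0. \]
\end{Theo}

This implies Theorem \ref{th1}, because linear waves in $H^{14}$ tend to $0$ in $W^{1,\infty}$.

\begin{Rem}[Scope of the theorem]
For unweighted data, even the linear flow has no pointwise rate of decay and no $L^2_tL^\infty_x$ bound. We do not prove the case $s'=s$, and the exponent $15$ is not optimized.

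The third constraint cannot be dropped. Gavrilov \cite{Gav} constructed a nonzero steady incompressible Euler flow $(\mathsf w,\mathsf p)\in C_c^\infty(\R^3)$ with $\mathsf w\cdot\nabla\mathsf p=0$. Then $\tau=\tau_0-\ve^2\mathsf p$, $v=\ve\sqrt\tau\,\mathsf w$, $b=d=0$ is a stationary solution of \eqref{ABI}, arbitrarily close to a constant state.
\end{Rem}

\subsection{Statement of the a priori estimates}

Let $P_\nu$, $\nu\in2^{\mathbb Z}$, be the homogeneous Littlewood-Paley projections, and write $\|\cdot\|_r$ for the norm of $L^r(\R^3)$. The profile of $f$ is $e^{-t\cJ(\nabla)}f(t)$. The space $\sV^r$ consists of the right-continuous functions whose profile has bounded $r$-variation in $L^2$. Its norm is this variation plus the $L^\infty L^2$ norm. The space $\sU^r$ is atomic. Its atoms have profiles $\sum_k1_{[t_k,t_{k+1})}f_k$, for finite partitions of $\R$, with $\sum\|f_k\|_2^r=1$.

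Extend a solution $u$ of \eqref{equ} on $[0,T]$ to all times by the linear flow, and set
\[ \|u\|_{X,T}=\|u\|_{L^\infty H^{14}}+\sup_\nu\jp\nu^8\|P_\nu u\|_{\sU^2},\qquad \beta_q(t)=\sum_\nu(\nu^{-2/3}+\nu^{13/2})\|P_\nu u(t)\|_q. \]
From now on $\frac1p+\frac1q=\frac12$, and $q_0$ is a large constant. In sections \ref{sec_disp} and \ref{sec_en} we assume that $T\ge1$ and $\|u\|_{X,T}\le\ve$, with $\ve$ small depending only on $U_0$, and we prove the next two propositions.

\begin{Prop}[Dispersive estimate]\label{prop_disp}
For all $\nu$ and all $q\ge q_0$,
\[ \|P_\nu(u-e^{t\cJ(\nabla)}u(0))\|_{\sU^2}\lesssim\ve^2\min(\nu^{1/12},\nu^{-8}),\qquad \|\beta_q\|_{L^p}\lesssim\ve\sqrt q. \]
\end{Prop}

\begin{Prop}[Energy estimate]\label{prop_en}
Let $s\ge15$, $\Lambda\ge1$, $q=q_0+\log\Lambda$ and $w(\xi)=\jp\xi^s\jp{\xi/\Lambda}^{-s}$. Then
\[ \sup_{[0,T]}\|w(D)u\|_2\le C_s\big(\|u(0)\|_{H^s}+\ve^{3/2}\big)\exp\big(C_s\|\beta_q\|_{L^p(0,T)}^p\big). \]
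\end{Prop}

These imply global existence. Since $q^{p/2}\lesssim q$, the exponential is $\lesssim\Lambda^{C\ve^2}$. Moreover $w\ge1$, and $w\sim\Lambda^s$ for $|\xi|\sim\Lambda$. Taking $s=15$ and summing over dyadic $\Lambda$, we get
\[ \|u\|_{X,T}\le C\|u(0)\|_{H^{15}}+C\ve^{3/2}. \]
By the local theory of symmetric systems, $\|u\|_{X,1}\le C\|u(0)\|_{H^{15}}$, and the solution continues in $H^s$ as long as it is bounded in $H^{14}$. The norm $\|u\|_{X,T}$ is continuous in $T$, because the $\sU^2$ norm of a Duhamel integral is bounded by the $L^1L^2$ norm of the source. A continuity argument with $\ve=4C\|u(0)\|_{H^{15}}$ gives the first part of Theorem \ref{th2}, since $\|u\|_{W^{6,\infty}}\lesssim\min(\ve,\beta_q)$.

\section{General inequalities}\label{sec_gen}

\subsection{Identities for the wave symbol}

A function with $\widehat f\in\Ran\cJ$ is the sum of $f^\pm=\Pi(\pm D/|D|)f$, and we identify it with the pair $(f^+,f^-)$. We also use arbitrary pairs of $\mathbb C^{10}$-valued functions. On the component $\pm$, write $\xi=\sigma\omega$ with $\sigma=\pm|\xi|$ and $\omega\in S^2$. Set $\cL=\partial_t-i\sigma(D)$.

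A symbol $m$ is a function of $(\sigma_j,\omega_j)_{j=1,2,3}\in(\R^*\times S^2)^3$ with values in bilinear maps. It defines
\[ \widehat{T_m(f,g)^{\pm_3}}(\xi_3)=\sum_{\pm_1,\pm_2}\int_{\xi_1+\xi_2=\xi_3}m\big(\widehat{f^{\pm_1}}(\xi_1),\widehat{g^{\pm_2}}(\xi_2)\big)\frac{d\xi_1}{(2\pi)^3}, \]
and $T_m(f)$ denotes the operator $T_m(f,\cdot)$. We identify symbols that agree on $\{\xi_1+\xi_2=\xi_3\}$. With $\varphi=\sigma_1+\sigma_2-\sigma_3$,
\begin{equation}\label{leib}
\cL T_m(f,g)=T_m(\cL f,g)+T_m(f,\cL g)+T_{i\varphi m}(f,g).
\end{equation}
Let $\theta_{jk}=|\omega_j-\omega_k|$ and $\Theta^2=\theta_{12}^2+\theta_{13}^2+\theta_{23}^2\le9$. The relation $\sigma_1\omega_1+\sigma_2\omega_2=\sigma_3\omega_3$ gives
\begin{gather}
2\varphi=\sigma_1\theta_{13}^2+\sigma_2\theta_{23}^2,\qquad \sigma_3(\omega_3-\omega_2)=\sigma_1(\omega_1-\omega_2)+\varphi\,\omega_2,\label{id1}\\
(\sigma_1+\sigma_2+\sigma_3)\varphi=\sigma_1\sigma_2\theta_{12}^2,\qquad \frac1\varphi=\frac{2(\sigma_1^2+\sigma_2^2+\sigma_3^2)-\varphi^2}{\sigma_1\sigma_2\sigma_3\Theta^2}.\label{id2}
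\end{gather}
The first identity comes from the scalar product with $\omega_3$, the second is a rearrangement, and the third comes from squaring. The last follows by adding the third and its two analogues, after solving for $\theta_{jk}^2$.

\subsection{Inequalities with a symbol}

For dyadic $\theta\le1$, let $\cS_\theta$ be the class of symbols supported in $\Theta\le100\theta$ whose iterated derivatives by $\sigma_j\partial_{\sigma_j}$ and $\theta\nabla_{\omega_j}$ are bounded. Membership is always uniform in the parameters. Let $\cN\subset\cS_1$ consist of the symbols which vanish with their first derivatives at $\Theta=0$. By Proposition \ref{prop_null}, \eqref{equ} reads
\[ \cL u=T_n(u,u)+N_3,\qquad n=i\sigma_3G\in\sigma_3\cN,\qquad N_3=\cJ(\nabla)O(u^3). \]
Fix an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $\chi_{\le\theta}=\chi(\Theta/4\theta)$ and $\chi_\theta=\chi_{\le\theta}-\chi_{\le\theta/2}$. Then $\chi_{\le1}=1$ and $\chi_{\le\theta}\cN\subset\theta^2\cS_\theta$. By \eqref{id2},
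\begin{equation}\label{nf}
\chi_\theta\,n/\varphi\in(\sigma_1/\sigma_2+\sigma_2/\sigma_1)\,\cS_\theta.
\end{equation}

Cover $S^2$ by caps $\kappa$ of radius $\theta$ with bounded overlap. Write $P_\mu=\sum_\kappa P_{\mu,\kappa}$, where $P_{\mu,\kappa}$ localizes smoothly to the \emph{sector} $\{|\sigma|\sim\mu,\ \omega\in\kappa\}$. Its kernel is bounded in $L^1$, as one sees by rescaling the sector, whose size is $\mu\times\mu\theta\times\mu\theta$. Set
\[ |f|_{\mu,\theta}=\sup_\kappa\|P_{\mu,\kappa}f\|_\infty\lesssim\min\big(\|P_\mu f\|_\infty,\ \mu^{3/2}\theta\|P_\mu f\|_2\big). \]
The norm of an operator on $L^2$ is written $\|\cdot\|$.

\begin{Lem}\label{lem_symb}
Let $m\in\cS_\theta$ and $\frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1$.
\begin{itemize}
\item[(a)] If each $f_j$ has its spectrum in a sector of aperture $O(\theta)$, then $|\langle T_m(f_1,f_2),f_3\rangle|\lesssim\prod\|f_j\|_{p_j}$. One factor with $p_j=2$ may be left unlocalized.
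\item[(b)] $\|T_m(P_\mu f)\|\lesssim|f|_{\mu,\theta}$.
\item[(c)] $|T_m(P_{\nu_1}f,P_{\nu_2}g)|_{\mu,\theta'}\lesssim\|P_{\nu_1}f\|_\infty\|P_{\nu_2}g\|_\infty$ for $\theta'\le\theta$.
\item[(d)] $|\langle T_m(P_\mu f_1,f_2),f_3\rangle|\lesssim\theta^{-C}\|P_\mu f_1\|_{p_1}\|f_2\|_{p_2}\|f_3\|_{p_3}$ for $p_2,p_3\in[\frac43,4]$.
\end{itemize}
\end{Lem}

\begin{proof}
On a product of sectors, expand $m$ in Fourier series in the variables $(\log|\sigma_j|,\omega_j/\theta)$. This gives a rapidly convergent sum of products of multipliers, whose kernels have polynomially growing $L^1$ norms. H\"older's inequality yields (a). If $p_j=2$, it suffices to expand in the other two variables.

Only caps at distance $O(\theta)$ interact, so (a) gives (c). It also gives (b), by Cauchy-Schwarz over the caps and over the dyadic blocks $|\sigma_2|\sim|\sigma_3|\gg\mu$. Outside these blocks, one of $|\sigma_2|,|\sigma_3|$ is comparable to $\mu$, and the other needs no dyadic localization.

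For (d), each seminorm of $m$ in $\cS_1$ is bounded by a power of $1/\theta$. Expand in the localized variables and apply Mikhlin's theorem in the remaining one. Where $|\sigma_2|\gg\mu$, first substitute $\xi_3=\xi_1+\xi_2$.
\end{proof}

\subsection{Functional inequalities}

We use the following standard facts, see \cite[Section 2]{HHK}.
\begin{itemize}
\item $\sU^2\subset\sV^2$, and $\sV^r\subset\sU^{\tilde r}$ for $r<\tilde r$. Directly from the definitions, $\|f\|_{\sU^r}\le\|f\|_{\sU^2}$ and $\|f\|_{\sV^r}\lesssim\|f\|_{\sV^2}^{2/r}\|f\|_{L^\infty L^2}^{1-2/r}$ for $r\ge2$.
\item If $f(0)=0$ and $\cL f\in L^1L^2$ is supported in a bounded interval $I\subset[0,\infty)$, then
\begin{equation}\label{dual}
\|f\|_{\sU^2}\lesssim\sup\Big\{\Big|\int\langle\cL f,g\rangle dt\Big|:\ \|g\|_{\sV^2}\le1,\ \operatorname{supp}g\subset I\Big\}.
\end{equation}
\item Let $\cM_{<\gamma}$ be the smooth truncation of the profile to time frequencies $\lesssim\gamma$, and $\cM_{\ge\gamma}=1-\cM_{<\gamma}$. These operators are bounded on $\sV^r$, and
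\begin{equation}\label{mod}
\|\cM_{\ge\gamma}f\|_{L^2_{t,x}}\lesssim\min\big(\gamma^{-1/2}\|f\|_{\sV^2},\ \gamma^{-1}\|\cL f\|_{L^2_{t,x}}\big).
\end{equation}
\end{itemize}

\begin{Lem}[Strichartz estimates]\label{lem_str}
Let $a_k$ be multipliers supported in $|\xi|\sim\lambda$ with $\sum|a_k|^2\lesssim1$. For $\frac{12}5\le q<\infty$,
\[ \|a_k(D)f\|_{L^p_t\ell^2_kL^q_x}\lesssim\sqrt q\,\lambda^{2/p}\|f\|_{\sU^p}. \]
If each $a_k$ is supported in a cube of side $\mu\lesssim\lambda$, then $\|a_k(D)f\|_{L^4_t\ell^2_kL^4_x}\lesssim(\mu\lambda)^{1/4}\|f\|_{\sU^4}$.
\end{Lem}

\begin{proof}
By the atomic structure and Minkowski's inequality, it suffices to treat one multiplier and one free wave. We use the $TT^*$ argument. For $\lambda=1$, the $L^{q'}\to L^q$ norm of the localized propagator is at most $C|t|^{-1+2/q}$. Convolution with $|t|^{-1+2/q}$ maps $L^{p'}(\R)$ to $L^p(\R)$ with norm $O(q)$, by the sharp Hardy-Littlewood-Sobolev inequality \cite{Lie}. Scaling gives the first bound. The second is from \cite{KT}: on a cube, the kernel of the propagator is $O(\mu^3(1+|t|\mu^2/\lambda)^{-1})=O(\mu\lambda/|t|)$.
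\end{proof}

\begin{Lem}\label{lem_loc}
If $J$ is a time interval of length $(\mu\theta^2)^{-1}$, then
\[ \sup_J|f|_{\mu,\theta}\lesssim\int_J\big(\mu\theta^2|f|_{\mu,\theta}+|\cL f|_{\mu,\theta}\big)dt. \]
\end{Lem}

\begin{proof}
On a sector, $\sigma$ is a linear function of $\xi$ plus $\mu\theta^2$ times a smooth function of the rescaled variables. So the localized propagator has a kernel bounded in $L^1$ for $|t|\le|J|$. Apply Duhamel's formula and average over the initial time in $J$.
\end{proof}

The next lemma is a form of the operator Bernstein inequality, see \cite{AP}.

\begin{Lem}\label{lem_bern}
If the scalar function $a$ has its spectrum in $\prod_j[-\nu_j,\nu_j]$, then for any operator $Z$,
\[ \|[Z,a]\|\lesssim\|a\|_\infty\sum_j\nu_j\|[Z,x_j]\|. \]
Consequently $\|[Z,a]\|\lesssim\|a\|_{W^{2,\infty}}\sum_j\|[Z,x_j]\|$ for general $a$.
\end{Lem}

\begin{proof}
Rescale to $\nu_j=1$. With $h=x'-x$, we have $a(x')-a(x)=\sum h_jk_j(x,x')$, where
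\[ k_j=\chi(|h|)\int_0^1\partial_ja(x+th)\,dt+(a(x')-a(x))\,(1-\chi(|h|))\frac{h_j}{|h|^2}. \]
The Fourier transform of $(1-\chi(|h|))h_j/|h|^2$ is integrable in dimension $3$. Taking Fourier transforms in $h$, we write $k_j$ as a superposition of products $a_1(x)a_2(x')$ with $|a_i|\le1$, of total mass $O(\|a\|_\infty)$. Multiplying the kernel of $[Z,x_j]$ by $k_j$ therefore multiplies its norm by at most $C\|a\|_\infty$. The last claim follows by dyadic decomposition.
\end{proof}

\section{Dispersive estimate}\label{sec_disp}

Interpolating the two parts of the $X$-norm,
\begin{equation}\label{Vr}
\|P_\nu u\|_{\sV^3}\lesssim\ve\jp\nu^{-10},\qquad \|P_\nu u\|_{\sV^8}\lesssim\ve\jp\nu^{-25/2}.
\end{equation}
By Lemma \ref{lem_str}, $u$ is $O(\ve)$ in $L^4W^{6,4}$, in $L^{12/5}W^{6,12}$ and in $L^{12}W^{12,12/5}$. Leibniz' rule then gives, on $[0,T]$,
\begin{equation}\label{source}
\|P_\nu\cL u\|_{L^2_{t,x}}+\|P_\nu N_3\|_{L^{4/3}_{t,x}}\lesssim\ve^2\nu\jp\nu^{-12}.
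\end{equation}
Outside $[0,T]$ we have $\cL u=0$. The geometric mean of the two bounds in \eqref{mod} is therefore
\begin{equation}\label{mod2}
\|\cM_{\ge\gamma}P_\nu u\|_{L^2_{t,x}}\lesssim\ve\gamma^{-3/4}\nu^{1/2}\jp\nu^{-10}.
\end{equation}

\begin{Lem}\label{lem_tri}
Let $k\in\{1,2,3\}$ and $m\in\sigma_k\cN$. Let $f_k=P_\nu g$, where $g$ is supported in $[0,T]$ and $\|g\|_{\sV^2}\le1$, and let $f_j=u$ for $j\ne k$. Then
\[ \Big|\int\langle T_{\chi_\theta m}(f_1,f_2),f_3\rangle dt\Big|\lesssim\ve^2\theta^{1/2}\min(\nu^{1/12},\nu^{-8}). \]
\end{Lem}

\begin{proof}
Localize the two factors $u$ dyadically. Call the factor of smallest frequency $\mu$ \emph{low}. The other two, called \emph{high}, have frequencies comparable to some $\lambda$. The symbol is in $\nu\theta^2\cS_\theta$, and $|\varphi|\gtrsim\mu\theta^2$ on its support by \eqref{id2}.

Take $\gamma=c\mu\theta^2$ with $c$ small. The integral vanishes if $\cM_{<\gamma}$ is applied to all three factors. So we may assume that one factor carries $\cM_{\ge\gamma}$, and that the others carry $\cM_{<\gamma}$ or nothing. Put the first in $L^2_{t,x}$, using \eqref{mod} for $g$ and \eqref{mod2} for $u$. Decompose the other two into sectors, and apply Lemma \ref{lem_symb}(a), Cauchy-Schwarz and Lemma \ref{lem_str}, as follows.
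\begin{itemize}
\item If they are the low factor and a high one, use $L^{12/5}L^{12}\times L^{12}L^{12/5}$. This costs $\mu^{5/6}\lambda^{1/6}$ times their norms in $\sV^2$ and $\sV^3$ respectively.
\item If both are high, decompose them also into cubes of side $\mu$. Each cube interacts with $O(1)$ others. Using $L^4\times L^4$ costs $(\mu\lambda)^{1/2}$ times their norms in $\sV^3$.
\end{itemize}
At least one high factor is $u$, and it contributes $\jp\lambda^{-10}$ by \eqref{Vr} or \eqref{mod2}. We obtain $\ve^2\jp\lambda^{-10}$ times the following quantity.
\[ \begin{array}{c|cccc}
\text{factor carrying }\cM_{\ge\gamma}&u\text{ high}&g\text{ high}&u\text{ low}&g\text{ low}\\ \hline
\text{bound}&\theta^{1/2}\mu^{1/12}\lambda^{5/3}&\theta\mu^{1/3}\lambda^{7/6}&\theta^{1/2}\mu^{1/4}\lambda^{3/2}&\theta\mu\lambda^{1/2}
\end{array} \]
Each entry is $\lesssim\theta^{1/2}\mu^{1/12}\lambda\jp\lambda^{2/3}$. Since $\nu=\mu$ or $\nu\sim\lambda$, summation gives the result.
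\end{proof}

Apply the lemma with $m=n$ and sum over $\theta$. Estimate $N_3$ by \eqref{source} and $\|P_\nu g\|_{L^4_{t,x}}\lesssim\nu^{1/2}$. By \eqref{dual}, this proves the first bound of Proposition \ref{prop_disp}. The second follows from Lemma \ref{lem_str} and $\|P_\nu u\|_{\sU^2}\le\ve\jp\nu^{-8}$.

\section{Energy estimate}\label{sec_en}

Fix $s,\Lambda,q,w$ as in Proposition \ref{prop_en}. Constants may now depend on $s$, but not on $\Lambda$ or $T$. The weight $w$ is nondecreasing in $|\xi|$, bounded by $\Lambda^s$, and satisfies $|\nabla^kw|\lesssim\jp\xi^{-k}w$. Set
\[ \|f\|_{\cB}=\sum_\nu(\nu^{-1/2}+\nu^5)\|P_\nu f\|_\infty,\qquad \|f\|_*=\sum_\nu(\nu^{-1/2}+\nu)\|P_\nu f\|_\infty, \]
and $\alpha(t)=\|u(t)\|_\cB\lesssim\ve$, $\beta=\beta_q$. Bernstein's inequality and the equation give
\begin{equation}\label{alpha}
\alpha+|\alpha'|\lesssim\beta,\qquad \|\cL u\|_*\lesssim\alpha^2,\qquad \|\cL u\|_{H^{12}}\lesssim\alpha.
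\end{equation}

\subsection{Quasi-linear structure}

We split symbols smoothly between three regions:
\[ \text{I: }10|\sigma_1|\le|\sigma_2|,|\sigma_3|,\ \sigma_2\sigma_3>0;\qquad \text{II: }|\sigma_2|+|\sigma_3|\lesssim|\sigma_1|;\qquad \text{III: }10|\sigma_1|\le|\sigma_2|,|\sigma_3|,\ \sigma_2\sigma_3<0. \]
In region III we have $\Theta\ge1$. Let $\cS_\theta^*$ consist of the symbols of $\cS_\theta$ whose part in region III lies in $(\sigma_1/\sigma_2)\cS_\theta$. A symbol is \emph{scalar} if it multiplies its second argument by a linear form of the first.

For $j=1,2$, we write $O_j$ for an operator whose norm from $L^a$ to $L^b$ is $\lesssim\beta^j$ when $\frac1b=\frac1a+\frac jq$, and $\lesssim\alpha^j$ when $b=a$, for all $a,b\in[\frac43,4]$. We write $O_jz$ for any function obeying the corresponding bounds in terms of $z$.

Let $z=w(D)u$, and define the pair $y=\mathbf\Pi z$ by
\[ y^\pm=\mathrm{Op}\big(\Pi(u(x),\pm\xi/|\xi|)\big)z. \]
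Here $\mathrm{Op}$ is the left quantization. By expansion in spherical harmonics, such operators are rapidly convergent sums of terms $a(u)m(D)$ with $m$ homogeneous. Thus $y=z+O_1z$, $\|y\|_2\sim\|z\|_2$ and $\|y\|_{W^{1,4}}\lesssim\|z\|_{W^{1,4}}$, with constants independent of $s$.

On pairs, write $\mathbf L=\mathrm{Op}(i\sigma\ell(u,\omega))=i\sigma(D)+\mathbf L_1+\mathbf L_2$, where $\mathbf L_1$ is the part linear in $u$. Let $\chi_{\rm I}(\sigma_1,\sigma_2,\sigma_3)$ be a cutoff to region I, even in $\sigma_1$, symmetric in $\sigma_2,\sigma_3$, and equal to $1$ there when $|\sigma_1|\ll|\sigma_2|$. Define
\[ \sv=\tfrac i2\chi_{\rm I}\big(\sigma_2\ell'(\omega_1,\omega_2)+\sigma_3\ell'(\omega_1,\omega_3)\big)\in\sigma_2\cN,\qquad V=T_\sv(u),\qquad W=\tfrac12(\mathbf L_2-\mathbf L_2^*). \]
For real $f$ and scalar $m$, the adjoint of $T_m(f)$ is obtained by conjugating $m$, changing $\sigma_1$ into $-\sigma_1$, and exchanging the indices $2$ and $3$. This changes the sign of $\sv$ and preserves $i\varphi$, $\Theta$ and $|\sigma_1|$. Hence $V$ is skew-symmetric. This remains true if $\sv$ is divided by $i\varphi$ or multiplied by real cutoffs in $\Theta$ and $|\sigma_1|$.

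\begin{Lem}\label{lem_diag}
We have $\cL y=(V+W+R)y+F$, where $F=O_2z$ and $R=T_\sr(u)$, with $\sr\in\sigma_1\cN$ and $\chi_\theta\sr/\varphi\in\cS_\theta^*$. Moreover $V-\mathbf L_1=O_1$ and $W-\mathbf L_2=O_2$.
\end{Lem}

\begin{proof}
\textbf{Remainders.} Let $m\in\sigma_1\cS_1$, and let $a$ vanish to order $j$ at $0$. Then $T_m(a(u))=O_j$, by Lemma \ref{lem_symb}(d) and $\sum_\mu\mu\|P_\mu f\|_r\lesssim\|f\|_{W^{2,r}}$. This covers $V-\mathbf L_1$. It also covers $[m_1(D),a(u)]m_2(D)$ when $m_1,m_2$ are homogeneous of degrees $(0,1)$ or $(1,0)$, and hence $W-\mathbf L_2$.

\textbf{Equation for $z$.} Write $w_j=w(\xi_j)$. Fix a smooth even $\varpi$ supported in $[-2,2]$ with $\varpi(t)+\varpi(1/t)=1$. The quadratic part of $\partial_tz$ is a bilinear expression in $(u,z)$ with symbol $2i\varpi(\sigma_1/\sigma_2)(w_3/w_2)\cJ(\xi_3)Q$. This differs from $2i\cJ(\xi_2)Q$ by an element of $\sigma_1\cS_1$.

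Next consider a monomial of degree $k\ge3$ in $H'(u)$. Singling out a factor of highest frequency, we write it as a sum of terms $fP_{\ge\mu}u$ or $fP_{>\mu}u$, where $f=\prod_{i<k}P_{\mu_i}u$ and $\mu=\max\mu_i$. For $\frac1b=\frac1a+\frac1r$,
\[ \|w(D)\partial_j(fP_{\ge\mu}u)-f\partial_jz\|_b\lesssim k^C\mu\|f\|_r\|z\|_a, \]
and likewise with $P_{>\mu}$. Indeed, where $z$ has frequency $\lesssim k\mu$, both terms obey this bound by Mikhlin's theorem. Elsewhere we apply the mean value theorem to the symbol and expand it in the frequency of $f$, as in Lemma \ref{lem_symb}(d). The sums over $\mu_i$ and $k$ converge, because $H$ is analytic and $\alpha$ is small. Thus
\[ \partial_tz=\mathbf Az+\mathbf Kz+O_2z, \]
where $\mathbf A=\mathrm{Op}(iA(u,\xi))$, and $\mathbf K=O_1$ is linear in $u$.

\textbf{Equation for $y$.} It follows that
\[ \partial_ty-\mathbf Ly=(\mathbf\Pi\mathbf A-\mathbf L\mathbf\Pi+\partial_t\mathbf\Pi+\mathbf\Pi\mathbf K)z+O_2z. \]
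Since $\Pi A=\ell\Pi$, the operator $\mathbf\Pi\mathbf A-\mathbf L\mathbf\Pi$ is a sum of terms $a_1(u)[m_1(D),a_2(u)]m_2(D)$ as above. So the bracket is an $O_1$ operator linear in $u$, plus $O_2$. Collecting the terms linear in $u$ by \eqref{leib}, we find $\cL y=(V+W)y+T_\sr(u,z)+O_2z$, where
\[ \sr=2i\sigma_3\varpi(\sigma_1/\sigma_2)\frac{w_3}{w_2}G+i\varphi\pi-\sv\,\Pi(\omega_2),\qquad \pi=\partial_u\Pi(0,\pm\omega_2)[\Pi(\omega_1)\cdot]\,\Pi(\omega_2), \]
and $\pm$ is the sign of $\sigma_2\sigma_3$. Once we know that $\sr\in\sigma_1\cS_1$, we may replace $T_\sr(u,z)$ by $Ry$.

\textbf{The symbol $\sr$.} In region II, the first term of $\sr$ lives where $|\sigma_1|\sim|\sigma_2|$, and the third where all frequencies are comparable. The claims follow term by term from \eqref{id1}, \eqref{id2} and \eqref{nf}.

Suppose $|\sigma_1|\ll|\sigma_2|$ and $\sigma_2\sigma_3>0$. Then $\varphi\in\sigma_1\cN$ by \eqref{id2}. By \eqref{pert}, the symbol $\sr-i\varphi\pi\in\sigma_2\cN$ vanishes when $(\sigma_3,\omega_3)=(\sigma_2,\omega_2)$. Apply Taylor's formula in these variables. The factor $\sigma_3-\sigma_2=\sigma_1-\varphi$ multiplies an element of $\cN$. The factor $\sigma_3(\omega_3-\omega_2)$ multiplies a symbol of $\cS_1$ vanishing at $\Theta=0$, and by \eqref{id1} it is itself $\sigma_1$ times such a symbol. So $\sr\in\sigma_1\cN$, and \eqref{id2} gives $\chi_\theta\sr/\varphi\in\cS_\theta$.

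Finally, suppose $|\sigma_1|\ll|\sigma_2|$ and $\sigma_2\sigma_3<0$. Substitute $\xi_3=\xi_1+\xi_2$. At $\sigma_1=0$ we have $\varphi=-2\sigma_3$, and $\pi=G$ by \eqref{pert}, so $\sr=0$. Hence $\sr\in\sigma_1\cS_1$. This suffices, because $\Theta\ge1$ and $|\varphi|\sim|\sigma_2|$.
\end{proof}

Fix $I=[t_0,t_1]\subset[0,T]$ with $\eta:=\|\beta\|_{L^p(I)}\le1$, and let $E=\sup_I\|y\|_2^2$. We will prove
\begin{equation}\label{goal}
\|y(t_1)\|_2^2-\|y(t_0)\|_2^2=2\operatorname{Re}\int_I\langle Ry+F,y\rangle dt\le C\eta E+C\ve^3.
\end{equation}
This implies Proposition \ref{prop_en}. Indeed, $[0,T]$ splits into $O(1+\|\beta\|_{L^p(0,T)}^p)$ intervals with $C\eta\le\frac12$, and on each of them $E\le2\|y(t_0)\|_2^2+2C\ve^3$.

Set $\mathsf z=\|z\|_2^{1-4/q}\|z\|_{W^{1,4}}^{4/q}$, which controls $\|y\|_p+\|z\|_p$. We have $\|z\|_{L^4W^{1,4}}\lesssim\Lambda^s\ve$ and $\Lambda^{1/q}\lesssim1$. By the inequalities of H\"older and Young, and since $\eta^2\lesssim\ve^2q$,
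\begin{equation}\label{quart}
\int_I\beta^2\mathsf z^2dt\lesssim\eta^2E^{1-4/q}(\ve^2)^{4/q}\lesssim\eta^2(E+\ve^2/q)\lesssim\eta^2E+\ve^4.
\end{equation}
This bounds the contribution of $F$ to \eqref{goal}, because $\|F\|_{p'}\lesssim\beta^2\|z\|_p$.

\subsection{Very small angles}

Take a dyadic $\theta_*\sim\Lambda^{-4s}$ and write
\[ R=R_*+\sum_\mu\sum_{\theta_*<\theta\le1}R_{\mu,\theta}(u),\qquad R_*=T_{\chi_{\le\theta_*}\sr}(u),\qquad R_{\mu,\theta}(f)=T_{\chi_\theta\sr}(P_\mu f). \]
Interpolate Lemma \ref{lem_symb}(b) with the case $p_1=4$ of (d). This shows that $R_*$ maps $L^p$ to $L^2$ and $L^2$ to $L^{p'}$, with norm $\lesssim\theta_*^{-4C/q}\beta\lesssim\beta$. So $\langle R_*y,y\rangle=\langle R_*z,z\rangle+O(\beta^2\mathsf z^2)$. Now apply Lemma \ref{lem_tri} with $k=1$, $m=\Lambda^{-2s}w_2w_3\sr$ and $g$ a multiple of $1_{[t_0,t_1)}u$. Summing over $\nu$ and over $\theta\le\theta_*$,
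\[ \Big|\int_I\langle R_*z,z\rangle dt\Big|\lesssim\Lambda^{2s}\theta_*^{1/2}\ve^3\lesssim\ve^3. \]
It remains to treat the operators $R_{\mu,\theta}(u)$.

\subsection{Commutator estimates}

Write $\{Z,X\}=ZX+X^*Z$, which equals $[Z,X]$ when $X$ is skew-symmetric. Define
\[ \|Z\|_\Lip=\|Z\|+\sup_{a,\mathsf m}\|[Z,a(x)\mathsf m(D)]\|. \]
The supremum is over scalar $a$ with $\|a\|_{W^{2,\infty}}\le1$ and over $\mathsf m=\sigma Y(\omega)$ with $\|Y\|_{C^k(S^2)}\le1$, for a large fixed $k$. This norm satisfies Leibniz' rule, and $\|Z^*\|_\Lip\lesssim\|Z\|_\Lip$ because $[a,\mathsf m(D)]$ is bounded. By Lemma \ref{lem_diag},
\begin{equation}\label{lipuse}
\|\{Z,V+R\}\|\lesssim\alpha\|Z\|_\Lip,\qquad \|\{Z,W\}\|\lesssim\alpha^2\|Z\|_\Lip.
\end{equation}

\begin{Lem}\label{lem_com}
Let $B=T_m(P_\mu f)$ with $m\in\cS_\theta^*$ and $|f|_{\mu,\theta}\le1$. Let $S=T_{\sigma_2m'}(P_\nu g)$ with $\|P_\nu g\|_\infty\le1$, where $m'\in\cS_\rho$ is scalar and supported in region I, and $\theta\le\rho\le1$. Then
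\[ \|B\|_\Lip\lesssim\jp\mu\theta^{-1},\qquad \|[B,S]\|\lesssim\mu+\nu\rho/\theta. \]
If $m$ vanishes in region III, then also $\|[B,S]\|_\Lip\lesssim\jp\mu\jp\nu\theta^{-1}(\mu+\nu\rho/\theta)$.
\end{Lem}

\begin{proof}
For the parts of $m$ in regions II and III, $B|D|$ and $|D|B$ have norm $O(\mu)$, and we estimate the two terms of each commutator separately. For the last claim, note that in region II the products $BS$ and $SB$ only involve frequencies $\lesssim\mu$. So assume that $m$ is supported in region I.

Write $\mathsf m(D)=\sum\partial_k\mathsf m_k(D)$ with $\mathsf m_k$ bounded. Then
\[ [Z,a\mathsf m(D)]=a[Z,\mathsf m(D)]+\sum_k\big([Z\partial_k,a]-Z(\partial_ka)\big)\mathsf m_k(D), \]
and Lemma \ref{lem_bern} gives
\begin{equation}\label{lipcrit}
\|Z\|_\Lip\lesssim\|Z\|+\sup_{\mathsf m}\|[Z,\mathsf m(D)]\|+\max_{j,k}\|[Z,x_j]\partial_k\|.
\end{equation}
The symbol of $[B,\mathsf m(D)]$ is $m\,(\mathsf m(\xi_2)-\mathsf m(\xi_3))\in\sigma_1\cS_\theta$. That of $[B,x_j]$ is $-i(\partial_{\xi_2^j}+\partial_{\xi_3^j})m\in(\theta\sigma_2)^{-1}\cS_\theta$. With Lemma \ref{lem_symb}(b), this proves the first bound.

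Both $B$ and $S$ send a sector of frequency $\lambda$ and aperture $\rho$ into $O(1)$ neighbouring sectors. By orthogonality, to bound $[B,S]$ we may localize both symbols in $\xi_2$ to a fixed dilate of one such sector. Let $e_1$ be its axis. Separating variables, we reduce to $S=\lambda\,m_3(D)\,a(x)\,m_2(D)$. Here $m_2,m_3$ are bumps adapted to the sector, $\|a\|_\infty\lesssim1$, and the spectrum of $a$ lies in a box of size $\nu\times\nu\rho\times\nu\rho$ centred at $0$.

In the symbol of $B$, the frequency $\xi_1$ lies in a box of size $\mu\times\mu\rho\times\mu\rho$. Hence $[B,m_i(D)]$ has its symbol in $(\mu/\lambda)\cS_\theta$. Next,
\[ \partial_{\xi^j}=\omega^j\partial_\sigma+\sigma^{-1}(e_j-\omega^j\omega)\cdot\nabla_\omega, \]
and $|e_1-\omega^1\omega|\lesssim\rho$ on the sector. So $\|[B,x_1]\|\lesssim\rho/(\lambda\theta)$, while $\|[B,x_j]\|\lesssim1/(\lambda\theta)$ for $j=2,3$. Lemma \ref{lem_bern} gives $\|[B,a]\|\lesssim\nu\rho/(\lambda\theta)$. The second bound follows.

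For the third, apply \eqref{lipcrit} and Jacobi's identity. As computed above, commuting $B$ or $S$ with $\mathsf m(D)$ preserves its class, up to a factor $\mu$ or $\nu$. Commuting with $x_j$ preserves its class up to a factor $O(1/(\lambda\theta))$, which compensates $\partial_k$. The second bound applies to each resulting term.
\end{proof}

\subsection{Normal form at a fixed angle}

\begin{Intuit}
Take $\mu=1$ and an interval $J$ of length $\theta^{-2}$, and let $\beta_J=\|\beta\|_{L^2(J)}$. A direct estimate of $R_{1,\theta}$ on $J$ costs $\theta\beta_J$. A normal form has size $|u|_{1,\theta}$, which is about $\theta\beta_J$, but each commutation with $V$ loses $\theta^{-1}$. After two normal forms the cost is $\theta^{-1}\beta_J^3$. We use the first bound when $\beta_J>\theta$ and the second otherwise. The result is at most $\beta_J^2$, and at a given time it is of this size for only $O(1)$ angles.
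\end{Intuit}

Fix $\mu$ and $\theta$, and abbreviate $|f|=|f|_{\mu,\theta}$. Let $\psi_j=1-\chi(\sigma_j/\theta)$ and $\zeta=1-\chi_{\le8\theta}=\sum_{16\theta\le\rho\le1}\chi_\rho$. Define
\begin{gather*}
B(f)=T_{\chi_\theta\sr/(i\varphi)}(P_\mu f),\qquad S=T_{\psi_1\zeta(\sv+\sr)/(i\varphi)},\qquad M=T_{(1-\psi_1\zeta)(\sv+\sr)},\\
K=T_{\psi_1\psi_2\zeta n/(i\varphi)},\qquad N=T_{(1-\psi_1\psi_2\zeta)n},\qquad \tilde u=u-K(u,u).
\end{gather*}
By \eqref{leib}, $\cL\tilde u=N(u,u)+\mathcal C$, where $\mathcal C=N_3-2K(u,\cL u)$. Put $c_\mu=\min(\mu^{1/2},\mu^{-3})$ and $e_\mu=\jp\mu^{5/2}c_\mu\sim\min(\mu^{1/2},\mu^{-1/2})$.

\begin{Lem}\label{lem_bounds}
For real $g$,
\begin{gather}
\|\{B(f),M(g)\}\|\lesssim\jp\mu\theta^{1/2}|f|\,\|g\|_*,\label{b1}\\
\|\{B(f),S(g)\}\|\lesssim\jp\mu\theta^{-1}|f|\,\|g\|_*,\qquad \|\{B(f),S(g)\}\|_\Lip\lesssim\jp\mu^2\theta^{-2}|f|\,\|g\|_*.\label{b2}
\end{gather}
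The bounds \eqref{b2} also hold with $(\mu\theta^2)^{-1}R_{\mu,\theta}$ in place of $B$. Moreover
\begin{gather}
|N(f,g)|+\mu\theta^2|K(f,g)|\lesssim c_\mu\theta^{1/2}\|f\|_\cB\|g\|_\cB,\label{b3}\\
|\mathcal C|+\alpha|K(u,u)|\lesssim c_\mu\theta^{1/5}\alpha^{9/4}.\label{b4}
\end{gather}
\end{Lem}

\begin{proof}
Write $1-\psi_1\zeta=\psi_1\chi_{\le8\theta}+(1-\psi_1)$. For the part of $M$ coming from $\sv$, apply Lemma \ref{lem_com} with $\rho=\theta$ to the first piece and with $\rho=1$ to the second. This gives $|f|$ times
\[ \sum_\nu\theta^2(\mu+\nu)\|P_\nu g\|_\infty+\sum_{\nu\lesssim\theta}(\mu+\nu/\theta)\|P_\nu g\|_\infty\lesssim\jp\mu\theta^{1/2}\|g\|_*. \]
The part of $M(g)$ coming from $\sr$ has norm $\lesssim\theta^{3/2}\|g\|_*$. This proves \eqref{b1}.

If $\theta\ge1/8$, then $S=0$. Otherwise $\chi_\theta$ vanishes in region III. By \eqref{id2}, $\chi_\rho\sv/\varphi\in(\sigma_2/\sigma_1)\cS_\rho$. Also
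\[ \sum_{\theta\le\rho\le1}\ \sum_{\nu\gtrsim\theta}\jp\nu\Big(\frac\mu\nu+\frac\rho\theta\Big)\|P_\nu g\|_\infty\lesssim\jp\mu\theta^{-1}\|g\|_*. \]
So Lemma \ref{lem_com} gives \eqref{b2} for the part coming from $\sv$. The part of $S(g)$ coming from $\sr$ has norm $\lesssim\log(2/\theta)\|g\|_*$ and $\Lip$ norm $\lesssim\theta^{-1}\|g\|_*$, and Leibniz' rule concludes. The same proof applies to $R_{\mu,\theta}$, since $\chi_\theta\sr\in\sigma_1\theta^2\cS_\theta$.

The symbol of $N$ is the sum of an element of $\sigma_3\theta^2\cS_\theta$ and of an element of $\sigma_3\cS_1$ supported where one input frequency is $\lesssim\theta$. Lemma \ref{lem_symb}(c) gives its bound. Let $L=\theta^{-1/2}\log(2/\theta)$. By \eqref{nf} and Lemma \ref{lem_symb}(b), (c),
\begin{gather*}
|K(f,g)|\lesssim L\min\big(\jp\mu^{-4}\|f\|_\cB\|g\|_\cB,\ \|f\|_*\|g\|_*\big),\\
\|K(f,g)\|_{H^{10}}\lesssim L\big(\|f\|_*\|g\|_{H^{12}}+\|f\|_{H^{12}}\|g\|_*\big).
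\end{gather*}
This proves \eqref{b3}. With \eqref{alpha}, it also bounds the left side of \eqref{b4} both by $L\alpha^3$ and by $L\theta\mu^{3/2}\jp\mu^{-10}\alpha^2$. Take the geometric mean with weights $\frac14$ and $\frac34$.
\end{proof}

Below, $S,M,K,N$ without argument are evaluated at $u$. The correction to the energy is $\langle Zy,y\rangle$, with
\[ Z=B(\tilde u)-\{B(\tilde u),S\}. \]
By \eqref{leib}, $[\cL,B(f)]=R_{\mu,\theta}(f)+B(\cL f)$ and $[\cL,S]=V+R-M+S(\cL u)$. Therefore $[\cL,Z]+\{Z,V+W+R\}=R_{\mu,\theta}(u)+\cE_4+\cE_5$, where
\begin{align*}
\cE_4={}&B(N)-R_{\mu,\theta}(K)+\{B(u),M\}-\{R_{\mu,\theta}(u),S\},\\
\cE_5={}&B(\mathcal C)-\{B(K),M\}\\
&-\{B(\cL\tilde u)-R_{\mu,\theta}(K),S\}\\
&+\{B(\tilde u),W-S(\cL u)\}-\{\{B(\tilde u),S\},V+W+R\}.
\end{align*}
With Lemma \ref{lem_diag}, this gives
\begin{equation}\label{ident}
\langle R_{\mu,\theta}(u)y,y\rangle=\frac d{dt}\langle Zy,y\rangle-\langle(\cE_4+\cE_5)y,y\rangle-\langle ZF,y\rangle-\langle Zy,F\rangle.
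\end{equation}

\paragraph{Quartic terms}
The operator $\cE_4$ is bilinear in $(u,u)$. Localize its two arguments at frequencies $\nu_1,\nu_2$, and extend $\langle\cE_4(f_1,f_2)g_1,g_2\rangle$ complex-bilinearly from real $f_1,f_2$. By \eqref{b1}--\eqref{b3}, its norm on $L^\infty\times L^\infty\times L^2\times L^2$ is
\[ \lesssim e_\mu\theta^{1/2}\prod_i(\nu_i^{-1/2}+\nu_i^5). \]
Applying Lemma \ref{lem_symb}(d) twice to each product, its norm on $L^4\times L^4\times W^{1,4}\times W^{1,4}$ is bounded by a fixed power of $\theta^{-1}(\mu+\mu^{-1})\prod_i(\nu_i+\nu_i^{-1})$. We use multilinear complex interpolation \cite[Theorem 4.4.1]{BL} with weight $4/q$ on the second bound, and sum over $\nu_1,\nu_2$. If $q_0$ is large,
\begin{equation}\label{E4}
|\langle\cE_4y,y\rangle|\lesssim e_\mu^{1/2}\theta^{1/4}\beta^2\mathsf z^2.
\end{equation}

\paragraph{Higher order terms}
By \eqref{b3} and \eqref{b4},
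\begin{equation}\label{tilde}
|\tilde u|\lesssim c_\mu\alpha,\qquad |\cL\tilde u|\lesssim c_\mu\alpha^2.
\end{equation}
Apply Lemmas \ref{lem_com}, \ref{lem_bounds} and \eqref{lipuse} to the three lines of $\cE_5$. We get
\begin{equation}\label{E5}
\begin{gathered}
\|Z\|\lesssim|\tilde u|\,(1+\jp\mu\theta^{-1}\alpha),\\
\|\cE_5\|+\alpha^2\|Z\|\lesssim e_\mu\theta^{1/5}\alpha^{9/4}+\jp\mu c_\mu\theta^{-1}\alpha^3+\jp\mu^2\theta^{-2}|\tilde u|\,\alpha^2.
\end{gathered}
\end{equation}

\subsection{Choice of the time intervals}

Starting from $t_0$, cut $I$ into consecutive intervals $J$ of length $(\mu\theta^2)^{-1}$, the last one being possibly shorter. Set $\beta_J=\|\beta\|_{L^2(J)}$. By H\"older's inequality,
\begin{equation}\label{hold}
\beta_J\le(\mu\theta^2)^{-1/q}\|\beta\|_{L^p(J)}.
\end{equation}
Call $J$ \emph{good} if it has full length and $\beta_J\le\theta$.

On the other intervals we use the direct bound $\|R_{\mu,\theta}(u)\|\lesssim\mu\theta^2c_\mu\alpha$, which gives
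\begin{equation}\label{bad}
\int_J\|R_{\mu,\theta}(u)\|\,dt\lesssim e_\mu\theta\beta_J.
\end{equation}

On a good interval, Lemma \ref{lem_loc} and \eqref{tilde} give
\[ \sup_J|\tilde u|\lesssim c_\mu(\mu^{1/2}\theta\beta_J+\beta_J^2)\lesssim\jp\mu^{1/2}c_\mu\theta\beta_J. \]
Sobolev's inequality in time and \eqref{alpha} give $\sup_J\alpha\lesssim\jp\mu^{1/2}\beta_J$. Also $\alpha^{9/4}\lesssim\beta^p$, since $p\le9/4$. So \eqref{E5} becomes
\[ \sup_J\|Z\|\lesssim e_\mu\theta\beta_J,\qquad \int_J\big(\|\cE_5\|+\alpha^2\|Z\|\big)dt\lesssim e_\mu\Big(\theta^{1/5}\int_J\beta^pdt+\theta^{-1}\beta_J^3\Big). \]

Integrate \eqref{ident} over each maximal union of consecutive good intervals. Except for at most two, the endpoints of these unions separate a good $J$ from some $J'$ with $\beta_{J'}>\theta\ge\beta_J$. The boundary term at such a point is controlled by the right side of \eqref{bad} for $J'$. For the two exceptional endpoints and for the short interval we use \eqref{hold}. With \eqref{E4} and \eqref{quart}, we obtain
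\begin{equation}\label{fixed}
\Big|\int_I\langle R_{\mu,\theta}(u)y,y\rangle dt\Big|\lesssim e_\mu E\sum_J\beta_J^2\min\Big(\frac{\beta_J}\theta,\frac\theta{\beta_J}\Big)+e_\mu^{1/2}\theta^{1/5}(\eta E+\ve^4).
\end{equation}

The last term is summable in $\mu$ and $\theta$. For the first, fix $\mu$ and $t\in I$, and let $x_\theta(t)=\beta_J/\theta$, where $J$ is the interval containing $t$ in the partition at angle $\theta$. The partitions are nested and become coarser as $\theta$ decreases. Hence $x_{\theta/2}\ge2x_\theta$, and
\[ \sum_{\theta\ge\theta_*}\min(x_\theta,x_\theta^{-1})\lesssim\min(1,x_{\theta_*})\le x_{\theta_*}^{p-2}. \]
Multiply by $\beta(t)^2$ and integrate over $I$. Denoting by $J_*$ the intervals at angle $\theta_*$, and using \eqref{hold},
\[ \sum_{\theta\ge\theta_*}\sum_J\beta_J^2\min\Big(\frac{\beta_J}\theta,\frac\theta{\beta_J}\Big)\lesssim\theta_*^{2-p}\sum_{J_*}\beta_{J_*}^p\le\theta_*^{2-p}(\mu\theta_*^2)^{-p/q}\eta^p\lesssim\mu^{-p/q}\eta^p. \]
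The last step holds because $p-2=2p/q$ and $\theta_*^{-1/q}\lesssim1$. Since $\sum_\mu e_\mu\mu^{-p/q}\lesssim1$, the sum of \eqref{fixed} over $\mu$ and $\theta>\theta_*$ is $\lesssim\eta E+\ve^4$. This proves \eqref{goal} and Proposition \ref{prop_en}.

\section{Scattering}\label{sec_scat}

Let $u$ be the global solution, and let $u^T$ be the extension of $u|_{[0,T]}$ by the linear flow. Fix $\nu$. We first show that $P_\nu u^T$ is a Cauchy family in $\sU^2$ as $T\to\infty$.

By \eqref{dual}, we must show that $\int\langle\cL u,P_\nu g\rangle dt\to0$, uniformly for $g$ in the unit ball of $\sV^2$ with compact support in $[T,\infty)$. For $N_3$ this follows from \eqref{source}. For the quadratic term, all the bounds on $u$ used in Lemma \ref{lem_tri} hold globally in time. By dominated convergence, it suffices to consider one term of its proof, with fixed angle and frequencies.

Such a term was bounded by $\int k(t)k_g(t)\,dt$. Here $k\in L^r(\R)$ for some $1<r<\infty$, and $k$ depends only on $u$. The function $k_g(t)$ is a spatial norm of $P_\nu g$, $\cM_{<\gamma}P_\nu g$ or $\cM_{\ge\gamma}P_\nu g$, and is bounded in $L^{r'}$. The time kernel of $\cM_{<\gamma}$ decays rapidly, so $k_g\to0$ on compact time intervals, uniformly in $g$. Hence the term tends to $0$.

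Thus $P_\nu u\in\sU^2$. It is therefore a limit in $\sU^2$ of finite sums of functions $1_I(t)e^{t\cJ(\nabla)}f$, with $\widehat f\in C_c^\infty(\R^3\setminus\{0\})$ valued in $\Ran\cJ$. Such functions are $O(\jp t^{-1+2/q})$ in $L^q$, so their $L^pL^q$ norms stay bounded as $q\to\infty$. With Lemma \ref{lem_str}, this gives $\|P_\nu u\|_{L^pL^q}=o(\sqrt q)$. Dominated convergence in $\nu$ then gives $\|\beta_q\|_{L^p}^p=o(q)$.

If $u(0)\in H^s$, Proposition \ref{prop_en} now yields
\[ \sup_{t\ge0}\|P_\Lambda u(t)\|_2\le\Lambda^{-s+o(1)}\qquad(\Lambda\to\infty). \]
So $u$ is bounded in $H^{s'}$ for every $s'<s$.

Each dyadic piece of the profile $e^{-t\cJ(\nabla)}u(t)$ has bounded $2$-variation, and so it converges in $L^2$. The high frequencies are uniformly small by the last bound, and the low frequencies by Proposition \ref{prop_disp}. Hence the profile converges in $H^{s'}$ for every $s'<s$. In particular $\|u(t)\|_\infty\to0$.

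Finally, $U-U_0$ is a linear function of $u$ plus a remainder whose $H^{s'}$ norm, for $s'\ge0$, is $\lesssim\|u\|_\infty\|u\|_{H^{s'}}\to0$. Undoing the changes of variables completes the proof of Theorem \ref{th2}.

\begin{thebibliography}{HITW}
\bibitem[AP]{AP} A. Aleksandrov, V. Peller, Operator Lipschitz functions, Russian Math. Surveys 71 (2016).
\bibitem[Anj]{Anj} P. Anjolras, Stability of the constant states in the augmented Born-Infeld system, arXiv:2310.05152.
\bibitem[BC]{BC} H. Bahouri, J.-Y. Chemin, \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides, Arch. Rational Mech. Anal. 127 (1994).
\bibitem[BL]{BL} J. Bergh, J. L\"ofstr\"om, \emph{Interpolation spaces}, Springer, 1976.
\bibitem[Bre]{Bre} Y. Brenier, Hydrodynamic structure of the augmented Born-Infeld equations, Arch. Rational Mech. Anal. 172 (2004).
\bibitem[CH]{CH} D. Chae, H. Huh, Global existence for small initial data in the Born-Infeld equations, J. Math. Phys. 44 (2003).
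\bibitem[Chr]{Chr} D. Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, Comm. Pure Appl. Math. 39 (1986).
\bibitem[GLY]{GLY} M. Gao, J. Li, H. Yin, Long time smooth solutions of 3D cubic quasilinear wave systems with small weakly decaying initial data, arXiv:2604.17683.
\bibitem[GY]{GY} M. Gao, H. Yin, Global classical solutions to 3D irrotational compressible Euler equations of Chaplygin gases with weakly decaying initial data, arXiv:2608.13166.
\bibitem[Gav]{Gav} A. V. Gavrilov, A steady Euler flow with compact support, Geom. Funct. Anal. 29 (2019).
\bibitem[HHK]{HHK} M. Hadac, S. Herr, H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009); erratum, 27 (2010).
\bibitem[HITW]{HITW} J. Hunter, M. Ifrim, D. Tataru, T. K. Wong, Long time solutions for a Burgers-Hilbert equation via a modified energy method, Proc. Amer. Math. Soc. 143 (2015).
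\bibitem[IPT]{IPT} M. Ifrim, B. Pineau, D. Tataru, Rough global solutions for 3D gravity waves with nonlocalized data, arXiv:2611.36584.
\bibitem[IT]{IT} M. Ifrim, D. Tataru, Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions, arXiv:2404.09970.
\bibitem[Jac]{Jac} R. Jackiw, A particle field theorist's lectures on supersymmetric, non-Abelian fluid mechanics and d-branes, arXiv:physics/0010042.
\bibitem[Kla]{Kla} S. Klainerman, The null condition and global existence to nonlinear wave equations, Lectures in Appl. Math. 23 (1986).
\bibitem[KT]{KT} S. Klainerman, D. Tataru, On the optimal local regularity for Yang-Mills equations in $\R^{4+1}$, J. Amer. Math. Soc. 12 (1999).
\bibitem[Lie]{Lie} E. Lieb, Sharp constants in the Hardy-Littlewood-Sobolev and related inequalities, Ann. of Math. 118 (1983).
\bibitem[Maj]{Maj} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.
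\bibitem[MS]{MS} S. Montgomery-Smith, Time decay for the bounded mean oscillation of solutions of the Schr\"odinger and wave equations, Duke Math. J. 91 (1998).
\bibitem[PS]{PS} F. Pusateri, J. Shatah, Space-time resonances and the null condition for first-order systems of wave equations, Comm. Pure Appl. Math. 66 (2013).
\bibitem[Sha]{Sha} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem[Spe]{Spe} J. Speck, The nonlinear stability of the trivial solution to the Maxwell-Born-Infeld system, J. Math. Phys. 53 (2012).
\bibitem[Yud]{Yud} V. Yudovich, Non-stationary flows of an ideal incompressible fluid, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
\bibitem[ZZ]{ZZ} Z. Zhang, Y. Zhou, Non-time-decaying global classical solutions to nonlinear wave equations in 3D under the null condition, arXiv:2608.29500.
\end{thebibliography}

\end{document}
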